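\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\z}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
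\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Quasi-isometries of small distortion]{Quasi-isometries of small distortion determine the Malcev completion of a nilpotent group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finitely generated torsion-free nilpotent group with a word metric there is $\delta>0$ with the following property: any other such group that is $(1+\delta,C)$-quasi-isometric to it, for any $C$, has the same real Malcev completion. Below this threshold we compute the optimal multiplicative constant exactly. As a consequence, every such group whose completion is not Carnot has two word metrics with isometric asymptotic cones and a multiplicative gap.

We deduce these results from a theorem on simply connected nilpotent Lie groups. If all pointed blow-downs of a quasi-isometry are close to graded isomorphisms, then the groups are isomorphic, and every extreme invariant-mean linearization is induced by an isomorphism. The proof deforms the shape of large balls to show that such a map is almost a homomorphism modulo a normal subgroup of class at most two.
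\end{abstract}

\maketitle

\section{Introduction}

Quasi-isometric simply connected nilpotent Lie groups are conjectured to be isomorphic \cite{FM}, \cite[Conjecture 19.114]{Co18}. We prove this for quasi-isometries whose multiplicative constant is close to one. Nothing is assumed about the groups or about the additive constant. We do not prove the conjecture for arbitrary multiplicative constants.

We begin with the hypothesis that the proof uses. Let $G,H$ be simply connected nilpotent Lie groups, identified with their Lie algebras $\g,\h$, and let $G_\infty,H_\infty$ be the associated Carnot groups. A \emph{pointed blow-down} of a quasi-isometry $f:G\to H$ is a map $G_\infty\to H_\infty$ obtained as a limit of the maps $g\mapsto f(x_j)^{-1}f(x_jg)$, rescaled by factors tending to infinity. Fix a Euclidean norm on the Lie algebra of $H_\infty$. We call $f$ \emph{$\eps$-affine} if for each pointed blow-down $F$ there is a graded isomorphism $A:H_\infty\to G_\infty$, which may depend on $F$, such that
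$$
 |F(AY)-Y|<\eps\qquad(|Y|\le1).
$$
This property passes to maps at bounded distance from $f$. An $\eps$-affine map can be far from every homomorphism, as contact flows on the Heisenberg group show. The first theorem confines this behavior to a small ideal.

\begin{mainthm}\label{thm:A}
There are ideals $\n\subseteq\ft$ of $\h$ with
$$
 [\h,\ft]\subseteq\n,\qquad[\ft,[\ft,\n]]=0,
$$
and with the following property. For every $\vartheta>0$ there is $\eps>0$ such that every $\eps$-affine quasi-isometry $G\to H$ is at bounded distance from a map whose projection to $\h/\n$ equals $\phi+\xi$. Here $\phi:\g\to\h/\n$ is a surjective homomorphism, and $\xi:G\to\ft/\n$ satisfies
\begin{equation}\label{eq:xi}
 |\xi(x)-\xi(y)|\le C(1+d(x,y))^\vartheta\qquad(x,y\in G).
\end{equation}
\end{mainthm}

Put $V_H=\h/[\h,\h]$. Mukherjee, Samanta and Thandar \cite{MST} attach to a quasi-isometry a compact convex set $\mathcal A(f)\subseteq\Hom(V_G,V_H)$ of averaged displacement maps; we recall it in Section \ref{sec:prelim}. They show that its extreme points are compatible with isomorphisms of cohomology rings. For $\eps$-affine maps these points come from isomorphisms of the groups.

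\begin{mainthm}\label{thm:B}
For every $H$ there is $\eps>0$ such that, if $f:G\to H$ is an $\eps$-affine quasi-isometry, then $G$ and $H$ are isomorphic. More precisely, every extreme point of $\mathcal A(f)$ is induced by a Lie group isomorphism $G\to H$.
\end{mainthm}

The hypothesis holds when $\mathcal A(f)$ is a single point, or is small in the sense of Corollary \ref{cor:small}. It also holds when the multiplicative constant is close to one. Let $\Gamma,\Gamma'$ be nontrivial finitely generated torsion-free nilpotent groups, with finite symmetric generating sets $S,S'$ and real Malcev completions $G,H$. Give $V_G,V_H$ the norms whose unit balls are the convex hulls of the images of $S,S'$. Let $\lambda_{\rm QI}(d_S,d_{S'})$ be the infimum of the multiplicative constants of quasi-isometries $(\Gamma,d_S)\to(\Gamma',d_{S'})$, and put
$$
 \lambda_{\rm Lie}(d_S,d_{S'}):=\inf\bigl\{\max(\|L\|,\|L^{-1}\|):L:V_G\to V_H\text{ is induced by an isomorphism }G\to H\bigr\}.
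$$
The infimum of the empty set is $\infty$.

\begin{mainthm}\label{thm:C}
For every $(\Gamma',S')$ there is $\delta>0$ such that, for every $(\Gamma,S)$,
$$
 \lambda_{\rm QI}(d_S,d_{S'})<1+\delta
 \quad\Longrightarrow\quad
 G\cong H\ \text{ and }\ \lambda_{\rm QI}(d_S,d_{S'})=\lambda_{\rm Lie}(d_S,d_{S'}).
$$
In particular, $\lambda_{\rm QI}(d_S,d_{S'})=1$ if and only if some isomorphism $G\to H$ induces an isometry of the asymptotic cones.
\end{mainthm}

This determines exactly when the multiplicative gap discovered in \cite{MST} occurs. There it is exhibited on one seven-dimensional lattice. It is in fact present on every lattice in every non-Carnot group.

\begin{mainthm}\label{thm:D}
Suppose that $S$ contains the identity. The word metrics $d_S$ and $d_{S^2}$ on $\Gamma$ have isometric asymptotic cones, and $\lambda_{\rm QI}(d_S,d_{S^2})>1$ if and only if $G$ admits no Carnot grading.
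\end{mainthm}

Pansu showed that $G_\infty$ is a quasi-isometry invariant \cite{Pa83,Pa89}. Groups with the same cone have been distinguished by Betti numbers \cite{Sh}, by cohomology rings \cite{Sa,GK,AY}, and by Dehn functions \cite{LPT,GLP}. Exact isometries of nilpotent Lie groups are affine \cite{KL}. Breuillard and Le Donne showed that isometric cones need not come from a $(1,C)$-quasi-isometry \cite{BL}. Uniformity in the basepoint matters in Theorem \ref{thm:B}, because every $G$ is sublinearly bi-Lipschitz equivalent to $G_\infty$ \cite{Co19}. The preprint \cite{Das} announces the full conjecture by way of the stronger assertion that integrable measure equivalence determines the Malcev completion. That assertion is incompatible with the theorem of Delabie, Llosa Isenrich and Tessera that groups with the same Carnot group are $L^p$ orbit equivalent for some $p>1$ \cite{DLT}. We therefore regard the conjecture as open.

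The brackets that distinguish $G$ from $G_\infty$ are polynomially small on a large ball, while our hypothesis allows errors of fixed relative size. We get around this by stretching the ball into a box of a different shape, one bounded factor at a time. At each step a compactness argument restores the accuracy, in the manner of Avellaneda and Lin \cite{AvL}. It rests on the Liouville theorem for Rockland operators \cite{HN,Ge}. Stretching two directions also stretches their bracket, as in H\"ormander's estimates \cite{Ho}, and this forces some components of the error to become small. Foliations preserved by maps of non-rigid Carnot groups are a related phenomenon \cite{Xie,KMX}. Once Theorem \ref{thm:A} is known, the Maurer--Cartan equation is essentially quadratic and can be averaged. This last step is a quantitative form of the vanishing of reduced cohomology used in \cite{Sh,Sa}.

\emph{Organization.} Section \ref{sec:prelim} collects the standard tools. Section \ref{sec:frames} introduces linear approximations on boxes, and Section \ref{sec:deform} shows that they persist when the boxes are deformed. Theorem \ref{thm:A} is proved in Section \ref{sec:ideals}, Theorem \ref{thm:B} in Section \ref{sec:average}, and Theorems \ref{thm:C} and \ref{thm:D} in Section \ref{sec:constants}.

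\section{Preliminaries}\label{sec:prelim}

The group $H$ is fixed throughout. It has dimension $n\ge1$ and step $s$, and by Pansu's theorem so does every $G$ quasi-isometric to it.

\subsection{Conventions}
We write $X*Y$ for the Baker--Campbell--Hausdorff product. Each Lie algebra carries a Euclidean norm and the corresponding left-invariant distance $d$. With $d(X):=d(0,X)$ one has $d(X)\le|X|\le C(1+d(X))^s$. Let $\deg X$ be the largest $a$ such that $X$ lies in the term $\h^a$ of the lower central series. Vectors act on functions as left-invariant vector fields. The increments of a map $F:G\to H$ are
$$
 \alpha_F(y,X):=(-F(y))*F(y*X).
$$
For smooth $F$, let $\omega_F:G\to\Hom(\g,\h)$ be its left logarithmic derivative. We call $F$ \emph{tame} if $\omega_F$ and each of its left-invariant derivatives is bounded. Every quasi-isometry is at bounded distance from a tame one: make it Borel and mollify it using the nilpotent center of mass \cite{KMX}.

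Dilating a bump function in coordinates adapted to the lower central series gives smooth probability densities $\chi_R$ on $G$, for $R\ge1$. They are supported in $\{d\le CR\}$, and $\|X\chi_R\|_{L^1}=O(1/R)$ for every left- or right-invariant field $X$.

\subsection{Blow-downs and averages}
Every sequence of basepoints and of scales tending to infinity has a subsequence along which a given quasi-isometry converges, locally uniformly, to a pointed blow-down. This blow-down is a bi-Lipschitz homeomorphism. It has a Pansu differential almost everywhere, and the differential is a graded isomorphism \cite{Pa89}. We write $D^1F$ for its first layer.

A \emph{F\o lner sequence} is a sequence of smooth compactly supported probability densities $p_j$ on $G$ with $\|Xp_j\|_{L^1}\to0$ for all $X\in\g$. For a bounded continuous map $\Theta$ from $G$ to a finite-dimensional space, let $\mathcal K(\Theta)$ be the set of limits of $\int\Theta p_j$ along F\o lner sequences. This set is compact and convex.

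\begin{lemma}[Extreme averages]\label{lem:extreme}
Let $k$ be an extreme point of $\mathcal K(\Theta)$. There are $x_j\in G$ and $R_j\to\infty$ with $\int\Theta(x_j*y)\chi_{R_j}(y)\,dy\to k$. If $(p_j)$ is a F\o lner sequence with $p_j$ supported in $\{d\le o(R_j)\}$, then
$$
 \int\Bigl|\int\Theta(x_j*y*g)p_j(g)\,dg-k\Bigr|\chi_{R_j}(y)\,dy\longrightarrow0.
$$
\end{lemma}

\begin{proof}
Arbitrary left translates of a F\o lner sequence form a F\o lner sequence. Hence the distance from $\int\Theta(x*g)p_j(g)\,dg$ to $\mathcal K(\Theta)$ tends to zero uniformly in $x$. For each $R$, the point $k$ lies in the closed convex hull of the averages of $\Theta$ against left translates of $\chi_R$. The only probability measure on $\mathcal K(\Theta)$ with barycenter $k$ is the Dirac mass, and the first assertion follows. The second follows for the same reason, since the inner integrals have $\chi_{R_j}$-mean $k+o(1)$.
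\end{proof}

Let $\pi:\h\to V_H$ be the projection. For a tame quasi-isometry put $\mathcal A(f):=\mathcal K(\pi\omega_f)$.

\begin{lemma}[Linearizations]\label{lem:A}
The set $\mathcal A(f)$ is the closed convex hull of the essential ranges of $D^1F$, over all pointed blow-downs $F$. Each extreme point is a value of some $D^1F$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth compactly supported probability density on $G_\infty$. Integration by parts shows that $\int\chi\,D^1F$ is the limit of the averages of $\pi\omega_f$ against the corresponding dilated and translated densities. Thus $D^1F\in\mathcal A(f)$ almost everywhere. By Lemma \ref{lem:extreme}, an extreme point is such an integral. It therefore equals $D^1F$ on a set of positive measure.
\end{proof}

In particular $\mathcal A(f)$ is defined for every quasi-isometry. For maps of lattices it agrees with the set of invariant-mean linearizations, by \cite[Theorem 5.6]{MST}.

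\subsection{Weights and boxes}
A \emph{weight} on a finite-dimensional Euclidean space is a function $w$ with values in $\RR\cup\{\infty\}$ such that each set $\{w\ge a\}$ is a subspace. A basis is \emph{adapted} to $w$ if each of these subspaces is spanned by basis vectors. Any two weights have a common adapted basis, even when one is defined only on a subspace. If $w$ is finite off the origin and $\tau\ge1$, put
$$
 B_w(\tau):=\conv\{\tau^{w(v)}v:|v|=1\}.
$$
This box is monotone in $w$. Write $\asymp$ for inclusion in both directions up to a constant factor. For finite families of vectors $v_k$ or functionals $p_k$, and numbers $c_k$,
\begin{align}
 \{w\ge a\}=\operatorname{span}\{v_k:c_k\ge a\}\text{ for all }a
 &\ \Longrightarrow\ B_w(\tau)\asymp\conv\{\pm\tau^{c_k}v_k\},\label{eq:W1}\\
 w(v)=\min\{c_k:p_k(v)\ne0\}\text{ for all }v
 &\ \Longrightarrow\ B_w(\tau)\asymp\{v:|p_k(v)|\le\tau^{c_k}\text{ for all }k\}.\label{eq:W2}
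\end{align}
To see this, extract a basis from the family greedily, by decreasing $c_k$ in the first case and increasing $c_k$ in the second. Only finitely many bases can result, so the constants do not depend on $\tau$ or on the $c_k$.

\subsection{A Liouville theorem}
The following lemma is close to a result of \cite{AL} when there are no pairs $Y_l,Y_l'$.

\begin{lemma}[Polynomial solutions]\label{lem:liouville}
Let $\fa$ be a nilpotent Lie algebra generated by finitely many vectors $X_i,Y_l,Y_l'$. Let $\psi$ be a continuous function of polynomial growth on the corresponding group. Suppose that, for some $k\ge1$, all the distributions $X_i^k\psi$ and $(Y_l^2-Y_l')\psi$ are polynomials. Then $\psi$ is a polynomial.
\end{lemma}

\begin{proof}
After pulling back, we may assume that $\fa$ is free nilpotent on these generators. Grade it by giving $Y_l'$ degree two and the other generators degree one. Let $D$ run over the operators $X_i^k$ and $Y_l^2-Y_l'$, and choose exponents $k_D\ge1$ so that $\mathcal R=\sum_D(D^*D)^{k_D}$ is homogeneous. Then $\mathcal R\psi$ is a polynomial, so $\mathcal R^N\psi=0$ for some $N$.

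Suppose that $\mathcal R^N$ kills a smooth vector $v$ of a unitary representation. By positivity, every $D$ kills $v$. Skew-symmetry gives $X_iv=0$. The real part of $\langle(Y_l^2-Y_l')v,v\rangle=0$ gives $Y_lv=0$, and then $Y_l'v=0$. So $v$ is invariant, and $\mathcal R^N$ is injective on the smooth vectors of every nontrivial irreducible unitary representation.

By Helffer--Nourrigat \cite{HN}, $\mathcal R^N$ is hypoelliptic. It is its own transpose. If a homogeneous left-invariant operator and its transpose are hypoelliptic, then every tempered distribution in its kernel is a polynomial \cite{Ge}, \cite[Theorem 3.2.45]{FR}.
\end{proof}

\section{Linear approximations on boxes}\label{sec:frames}

\begin{definition}[Absorbing ideal]
An ideal $\n\subseteq\h$ is \emph{absorbing} if for every $\vartheta>0$ there is $\eps>0$ with the following property. For every $G$ and every $\eps$-affine $f:G\to H$, there are a constant $C$ and homomorphisms $\phi_x:\g\to\h/\n$ such that
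\begin{equation}\label{eq:absorb}
 d\bigl(\pr\alpha_f(x,g),\phi_x(g)\bigr)\le C(1+d(g))^\vartheta\qquad(x,g\in G).
\end{equation}
Here $\pr:\h\to\h/\n$ is the projection.
\end{definition}

The ideal $\h$ is absorbing. \emph{From now on $\n$ is an absorbing ideal of least dimension.} The maps $\phi_x$ are bounded uniformly in $x$. They are unique when $\vartheta$ is small, because a polynomial map of sublinear growth is constant. Fix a linear section $\sigma$ of $\pr$ that respects the lower central series. For continuous $f$, define the \emph{models}
\begin{equation}\label{eq:model}
 F_x(g):=\alpha_f(x,g)*v_x(g),\qquad
 v_x(g):=\sigma\bigl((-\pr\alpha_f(x,g))*\phi_x(g)\bigr).
\end{equation}
They are continuous, $\pr F_x=\phi_x$, and $|v_x(g)|\le C(1+d(g))^{s\vartheta}$.

A \emph{Lie weight} is a weight $w\ge\deg$ on $\h$, finite off the origin, with $w([X,Y])\ge w(X)+w(Y)$. A \emph{state} is a pair $(w,m)$, where $w$ is a Lie weight and $m$ is a weight on $\n$ with
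$$
 0<m\le w,\qquad m([X,v])\ge w(X)+m(v)\quad(X\in\h,\ v\in\n).
$$
The boxes $\Lambda=B_w(\tau)$ and $M=B_m(\tau)$ satisfy
\begin{equation}\label{eq:boxes}
 M\subseteq\Lambda,\qquad[\Lambda,\Lambda]\subseteq C\Lambda,\qquad[\Lambda,M]\subseteq CM,
\end{equation}
where $C$ depends only on $\h$. We shall approximate maps on $\Lambda$ with errors in $M$.

\begin{definition}[Frame]
A \emph{$K$-frame} of type $(w,m,\tau)$ for $F:G\to H$ at $y$ is a linear isomorphism $A:\h\to\g$ such that, for all $Y,Y'\in\Lambda$,
\begin{align}
 A^{-1}[AY,AY']-[Y,Y']&\in KM,\label{eq:F1}\\
 \alpha_F(y,AY)-Y&\in KM.\label{eq:F2}
\end{align}
Its \emph{norm} is $\max(\|A\|,\|A^{-1}\|)$, computed in the fixed Euclidean norms.
\end{definition}

Put $Y*_AY':=A^{-1}(AY*AY')$. Then
\begin{equation}\label{eq:cocycle}
 \alpha_F\bigl(y,A(Y*_AY')\bigr)=\alpha_F(y,AY)*\alpha_F(y*AY,AY').
\end{equation}

\begin{lemma}[Comparison of frames]\label{lem:compare}
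For each $R\ge1$ there is $C=C(R,\h)$ with the following property. Let $K\le1/C$, let $A$ be a $K$-frame at $y$, and suppose that $K$-frames of the same type exist at all points of $y*A(C\Lambda)$. Let $Y\in R\Lambda$.
\begin{enumerate}
\item[(i)] $\alpha_F(y*AY,AY')-Y'\in CKM$ for all $Y'\in R\Lambda$.
\item[(ii)] If $A'$ is a $K$-frame at $y*AY$ whose two boxes agree with $\Lambda,M$ up to the factor $R$, then $(A'^{-1}A-1)\Lambda\subseteq C'KM$, where again $C'=C'(R,\h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work with arguments in a bounded multiple of $\Lambda$. By \eqref{eq:boxes} and \eqref{eq:F1}, a product changes by $O(K)M$ if $*$ is replaced by $*_A$ or if the factors change by $O(K)M$. So \eqref{eq:cocycle} gives (i) for $Y,Y'\in c\Lambda$, with $c$ small.

Suppose that two linear isomorphisms $A,A'$ satisfy \eqref{eq:F2} on $c\Lambda$, at the same point and with constant $O(K)$. Put $J=A'^{-1}A$. If the larger of the $\Lambda$-norms of $Y'$ and $JY'$ equals $c$, computing the increment along $AY'$ in both ways gives $JY'-Y'\in O(K)M$. Both norms are then at least $c/2$. By linearity,
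\begin{equation}\label{eq:unique}
 (J-1)\Lambda\subseteq O(K)M.
\end{equation}
This gives (ii) for $Y\in c\Lambda$. It also shows that $A$ satisfies \eqref{eq:F2} on $\frac12\Lambda$ at $y*AY$, with constant $O(K)$. A bounded number of repetitions reaches every $Y\in R\Lambda$. Finally, an increment along $Y'\in R\Lambda$ is a product of boundedly many short increments.
\end{proof}

By (i), changing the boxes by a bounded factor multiplies the constant of a frame by a bounded factor.

\begin{definition}[Admissible state]
A state $(w,m)$ is \emph{admissible} if for all $K,\beta,p>0$ there is $\eps>0$ with the following property. For every continuous $\eps$-affine $f$ there is $\tau_0$ such that, whenever $x\in G$, $\tau\ge\tau_0$ and $d(y)\le\tau^p$, the model $F_x$ has a $K$-frame of type $(w,m,\tau)$ at $y$ of norm at most $\tau^\beta$.
\end{definition}

\begin{lemma}[The initial state]\label{lem:initial}
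The state $(\deg,\deg|_\n)$ is admissible. The homomorphisms $\phi_x$ are surjective if $\eps$ is small.
\end{lemma}

\begin{proof}
Put $\Lambda=B_{\deg}(\tau)$. Compactness of the blow-downs gives $C_f$ such that, for every point $x'$ and every $\tau\ge C_f$, there is a linear map $A$ with
$$
 \alpha_f(x',AY)-Y\in C\eps\Lambda\qquad(Y\in2\Lambda).
$$
The map $A$ respects the lower central series, induces a graded isomorphism, and satisfies $\|A^{\pm1}\|\le C_f$. The constant $C$ depends only on $H$.

Take $x'=x*y$ with $d(y)\le\tau^p$. If $\eps$, and hence $\vartheta$, is small in terms of $p$, then the relevant values of $v_x$ are $O(\tau^{1/2})$. So for large $\tau$ the same estimate holds for $\alpha_{F_x}(y,AY)$, with $2C$ in place of $C$. Projecting it gives $(\phi_xA-\pr)\Lambda\subseteq2C\eps\pr\Lambda$.

Put $J=1+\sigma(\phi_xA-\pr)$. Then $(J-1)\Lambda\subseteq O(\eps)\Lambda$, so $\det J=1+O(\eps)$, and $J^{\pm1}$ is bounded independently of $x,y,\tau$. The map $A'=AJ^{-1}$ satisfies $\phi_xA'=\pr$, which proves surjectivity. It also shows that the errors of $A'$ in \eqref{eq:F1} and \eqref{eq:F2} lie in $\n$. For large $\tau$ they lie in $O(\eps)\Lambda$, because $A$ induces a graded isomorphism. Finally $\Lambda\cap\n\asymp B_{\deg|_\n}(\tau)$.
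\end{proof}

\begin{lemma}[Small error weights]\label{lem:floor}
For each proper subspace $\n_1\subsetneq\n$ there is $\vartheta_1>0$ such that no admissible state satisfies $\{m>\vartheta\}=\n_1$ with $0<\vartheta\le\vartheta_1$.
\end{lemma}

\begin{proof}
Consider such a state with $\vartheta<1/4$. Then $[\h,\n]\subseteq\n_1$. Let $A_\tau$ be a frame for $F_x$ at $0$ of norm at most $\tau^{1/4}$, and let $L_\tau:\g\to\h/\n_1$ be induced by $A_\tau^{-1}$. For $|X|\le\tau^{1/2}$ we have $A_\tau^{-1}X\in\Lambda$. Thus $F_x(X)=L_\tau X+O(\tau^\vartheta)$ modulo $\n_1$, and the error is central.

It follows that $\|L_{2\tau}-L_\tau\|=O(\tau^{\vartheta-1/2})$. The dyadic limit $\phi_x'$ is a homomorphism by \eqref{eq:F1}. Moreover $F_x(X)=\phi_x'X+O((1+|X|)^{2\vartheta})$ modulo $\n_1$, with central error and uniformly in $x$. If such states existed for arbitrarily small $\vartheta$, then \eqref{eq:model} would show that $\n_1$ is absorbing. This contradicts the choice of $\n$.
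\end{proof}

\section{Deformation of the boxes}\label{sec:deform}

Fix $0\ne q\in\n^*$ and $0<\theta<1/(2s+2)$. Let $\mu$ be the largest $a$ with $q(\n\cap\h^a)\ne0$. The algebra $\h$ acts on $\n^*$ by $Xp=-p\circ\ad X$. For a Lie weight $w$ and $v\in\n$, define
\begin{equation}\label{eq:dual}
 \widehat w(v):=\min\Bigl\{\mu-\sum_{i=1}^kw(X_i):k\ge0,\ (X_1\cdots X_kq)(v)\ne0\Bigr\},
 \qquad m_w:=\min(w|_\n,\widehat w).
\end{equation}
The empty minimum is $\infty$. If $m_w>0$, then $(w,m_w)$ is a state. For $w=\deg$ it is the state of Lemma \ref{lem:initial}. As $w$ increases, $\widehat w$ decreases, while $q$ remains $O(\tau^\mu)$ on $B_{m_w}(\tau)$.

\begin{definition}[Segment]\label{def:segment}
Take a Lie weight $w_{h_0}$, a finite list of \emph{moving vectors} $Y\in\h$, and nondecreasing affine functions $\nu_Y$ on $[h_0,h_1]$ with $\nu_Y(h_0)\le w_{h_0}(Y)$. Let $w_h$ be the least Lie weight with $w_h\ge w_{h_0}$ and $w_h(Y)\ge\nu_Y(h)$ for all moving $Y$. Put $m_h=m_{w_h}$. We call this family a \emph{segment} if, for some affine function $\ell\ge0$, the following hold.
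\begin{enumerate}
\item[(S1)] $m_h\ge\theta$ and $m_h\ge\min(\ell(h)+\theta\deg,\widehat w_h)$ on $\n$.
\item[(S2)] $\nu_Y\le\mu-\theta$ and $\nu_Y\le\ell+\theta\deg Y$ for each moving $Y$.
\item[(S3)] Either (a) each moving $Y$ lies in $\n$ and $\nu_Y(h)<\widehat w_h(Y)$ for $h<h_1$; or (b) the moving vectors come in pairs $Y,Y'$ with $Y^2q=Y'q$ and $\nu_{Y'}=2\nu_Y$.
\end{enumerate}
\end{definition}

The \emph{generators} are the moving vectors, with assigned weights $\nu_Y$, and the vectors of a basis adapted to $w_{h_0}$, with assigned weights $w_{h_0}$. The space $\{w_h\ge a\}$ is spanned by the brackets of generators of total assigned weight at least $a$. Likewise, in \eqref{eq:dual} it suffices to use generators and their assigned weights. Only finitely many brackets and words act nontrivially, so the flags of $w_h$ and $m_h$ change only finitely often.

A subinterval of a segment is a segment. After subdividing, we may therefore assume the following.
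\begin{itemize}
\item There is a basis $(Z_i)$ of $\h$, containing a basis of $\n$, adapted to all $w_h$ and $m_h$.
\item The functions $w_i=w_h(Z_i)$ and $m_k=m_h(Z_k)$ are affine in $h$, and $w_1\le\dots\le w_n$.
\item There is a second basis $(Z_k')$ of $\n$ adapted to $\deg$ and to all $m_h$.
\end{itemize}
We abbreviate the type $(w_h,m_h,\tau)$ to $(h,\tau)$, and put $C_1=2+\max_iw_{h_1}(Z_i)$.

\begin{lemma}[Improvement of frames]\label{lem:improve}
Given $\kappa,\eta>0$, there are $r\in(0,\frac12]$ and $D\ge1/r$ with the following property. Let $F:G\to H$ be continuous, $y\in G$, $(h_1-h)\log\tau\ge D$ and $1/\log\tau\le K\le1/D$. Suppose that, at every point within distance $\tau^{C_1}$ of $y$, the map $F$ has
\begin{enumerate}
\item[(a)] $K$-frames of type $(h,\tau')$ and norm at most $\tau^{\theta/3}$, for all $\tau'\in[\tau/D,D\tau]$;
\item[(b)] a $(K/D)$-frame of type $(h_0,\tau)$;
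\item[(c)] $(K/D)$-frames of type $(\deg,\deg|_\n,\tau')$ and norm at most $\sqrt{\tau'}$, for all $\tau'\ge\sqrt\tau$.
\end{enumerate}
Let $A'$ be a frame as in \textup{(a)} at $y$ with $\tau'=r\tau$. Then there is an $\eta K$-frame of type $(h,\tau)$ at $y$ of the form $A'(1+\gamma)$, where $\gamma:\h\to\n$ satisfies
\begin{equation}\label{eq:correction}
 |\gamma_{ki}|\le DK\tau^{m_k-w_i},\qquad\gamma_{ki}=0\ \text{ if }m_k-w_i>2\kappa.
\end{equation}
\end{lemma}

\begin{proof}
The number $r$ will be fixed in Step 6, in terms of $\kappa$, $\eta$ and the segment. Suppose that there are counterexamples with $D=j\to\infty$. Then $K\to0$ and $\tau\to\infty$. We usually omit $j$, and we pass to subsequences freely. In particular $h$ converges, and each power of $\tau$ considered below converges in $[0,\infty]$. Weights of limit objects are taken at the limit value of $h$. Write $\alpha=\alpha_F$, and let $\Lambda,M$ be the boxes of type $(h,\tau)$.

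\smallskip
\emph{Step 1. The limit algebra and module.}
Identify $\h$ with a fixed space $\fa$ using the basis $\tau^{w_i}Z_i$. Separately, identify $\n$ with a fixed space $\fm$ using the basis $\tau^{m_k}Z_k$. We use the first identification for arguments and the second for errors.

By \eqref{eq:boxes}, the brackets converge to a graded nilpotent Lie algebra structure on $\fa$ and a graded $\fa$-module structure on $\fm$. Multiply each generator by $\tau$ raised to its assigned weight. These vectors converge to homogeneous elements of $\fa$, which generate $\fa$ by \eqref{eq:W1}. We call them the \emph{old} and the \emph{moving} generators of $\fa$.

The functionals $\tau^{-\mu}q$ converge to $\bar q\in\fm^*$, which is supported in weight $\mu$. Let $\fb$ be the largest submodule contained in $\ker\bar q$. It is graded. If $v\in\fb$, then the corresponding vectors $v_j\in\n$ satisfy $(uq)(v_j)=o(\tau^{\mu-c})$ for each word $u$ in the generators of total assigned weight $c$. Put $\Xi=B_{(\ell+\theta\deg)|_\n}(\tau)$. By \eqref{eq:W2}, \eqref{eq:dual} and (S1),
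\begin{equation}\label{eq:separate}
 v\in\fb\ \text{ and }\ \bigl(v_j\in o(1)\Lambda\ \text{ or }\ v_j\in o(1)\Xi\bigr)
 \quad\Longrightarrow\quad v_j\in o(1)M,\ \text{ that is, }v=0.
\end{equation}

\emph{Step 2. The limit error.}
Let $A$ be a frame from (a) at $y$ and scale $\tau$. Define $\fm$-valued maps by
\begin{gather*}
 \alpha(y*AY,AY')=Y'+KU_j(Y,Y'),\qquad\alpha(y,AY)=Y*KV_j(Y),\\
 Y*_AY'=Y*Y'*KS_j(Y,Y').
\end{gather*}
They are locally bounded as $j\to\infty$, by Lemma \ref{lem:compare}. The $S_j$ are polynomials of bounded degree with $S_j(Y,0)=0$. Since $[M,M]\subseteq CM$, expanding \eqref{eq:cocycle} gives
\begin{equation}\label{eq:UV}
 U_j(Y,Y')=\frac{\ad Y'}{1-e^{-\ad Y'}}\Bigl(V_j(Y*_AY')-e^{-\ad Y'}V_j(Y)+S_j(Y,Y')\Bigr)+O(K).
\end{equation}

For $Y\in\fa$ and $\rho>0$, let $A_{Y,\rho}$ be a frame from (a) at $y*AY$ and scale $\rho\tau$. Take $A_{0,1}=A$ and $A_{0,r}=A'$. Write $A_{Y,\rho}^{-1}A=1+K\gamma_j(Y,\rho)$. By Lemma \ref{lem:compare}, $\gamma_j(Y,\rho)$ is bounded in $\Hom(\fa,\fm)$ for fixed $\rho$, locally uniformly in $Y$. Apply \eqref{eq:F2} to $A_{Y,\rho}$. For large $j$, and with constants independent of $Y$ and $\rho$,
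\begin{equation}\label{eq:holder}
 \bigl|\bigl(U_j(Y,Y')-\gamma_j(Y,\rho)Y'\bigr)_k\bigr|\le C\rho^{m_k}
 \quad\text{if }|Y_i'|\le c\rho^{w_i}\text{ for all }i.
\end{equation}
Since $m_k\ge\theta$, equations \eqref{eq:UV} and \eqref{eq:holder} give asymptotic equicontinuity of the $V_j$. So $U_j,V_j,S_j$ converge locally uniformly to continuous maps $U,V,S$. These satisfy \eqref{eq:UV} with the product of $\fa$ and no error term.

The norm bound in (a) gives $|\gamma_j(Y,\rho)_{ki}|\le CK^{-1}\tau^{2\theta/3+w_i-m_k}$. Hence
\begin{equation}\label{eq:vanish}
 \gamma_j(Y,\rho)_{ki}\longrightarrow0\qquad\text{if }m_k-w_i\ge\theta.
\end{equation}
To bound the other entries, choose a power of two $\rho$ comparable to $1+|Y|$. Apply Lemma \ref{lem:compare}(ii), at the scale of each link, along the chain
$$
 (Y,1),(Y,2),\dots,(Y,\rho),(0,\rho),\dots,(0,2),(0,1).
$$
A link at scale $2^l$ changes the $(k,i)$ entry by $O(2^{l(m_k-w_i)})+o(1)$. Summing and using \eqref{eq:holder}, we obtain
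\begin{equation}\label{eq:growth}
 |U(Y,Y')|\le C(1+|Y|)^\theta\qquad(|Y'|\le c).
\end{equation}
Iterating \eqref{eq:UV} along lines through the origin shows that $V$ has polynomial growth.

\smallskip
\emph{Step 3. Differential equations.}
Let $X\in\fa$ be homogeneous of weight $\nu$. Let $p\in\fm^*$ be supported in a single weight $a\ge\nu+\theta$. By \eqref{eq:holder} and \eqref{eq:vanish}, $p(U(Y,tX))=O(t^{a/\nu})=o(t)$ as $t\downarrow0$. Divide the limit of \eqref{eq:UV} by $t$. Writing $\equiv$ for equality of distributions modulo polynomials, we get
\begin{equation}\label{eq:pde}
 X\bigl(p(V)\bigr)\equiv(Xp)(V).
\end{equation}
Put $\psi=\bar q(V)$. For a word $u$ in homogeneous elements of total weight at most $\mu-\theta$, iteration gives
\begin{equation}\label{eq:words}
 u\psi\equiv(u\bar q)(V).
\end{equation}

Say that a function is \emph{polynomial along $X$} if a power of $X$ kills it. Let $\mathcal P\subseteq\fm^*$ be an $X$-stable subspace, and suppose that
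\begin{equation}\label{eq:linear}
 p(U(Y,tX))=t\,p(U(Y,X))\qquad(p\in\mathcal P,\ Y\in\fa,\ 0\le t\le1).
\end{equation}
Then \eqref{eq:UV} expresses $p(V(Y*tX))$ as a polynomial in $t$ of bounded degree. So $p(V)$ is polynomial along $X$ for every $p\in\mathcal P$.

\smallskip
\emph{Step 4. The function $\psi$ is a polynomial.}
Let $M^0\subseteq\Lambda^0\subseteq\Lambda$ be the boxes of type $(h_0,\tau)$. Let $\mathcal P\subseteq\fm^*$ be the space of limits of sequences in $\n^*$ that are bounded on both $M$ and $M^0$. It contains $\bar q$ and is stable under the old generators.

Let $X=\lim X_j$, with $X_j\in\Lambda^0$, be an old generator. Let $A^0$ be the frame from (b) at $y*AY$, and put $X_j'=A^{-1}A^0X_j$. For $0\le t\le1$,
$$
 tX_j'+KU_j(Y,tX_j')\in tX_j+(K/D)M^0.
$$
If $tX_j'\in2\Lambda$, this gives $tX_j'\in(1+O(K))\Lambda$. Hence $X_j'\in2\Lambda$ and $X_j'\to X$. Also $U_j(Y,tX_j')-tU_j(Y,X_j')\in(2/D)M^0$, which proves \eqref{eq:linear}. In particular $\psi$ is polynomial along every old generator.

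Assume (S3a), and let $Y$ be a moving vector. For $v\in M\subseteq\Lambda$,
$$
 |(\tau^{\nu_Y}Yq)(v)|=\tau^{\nu_Y}|(vq)(Y)|\le C\tau^{\mu+\nu_Y-\widehat w_h(Y)}=o(\tau^\mu).
$$
Here we used that $\widehat w_h(Y)-\nu_Y(h)$ is concave and positive on $[h_0,h_1)$, so it is at least $c(h_1-h)$. By \eqref{eq:words} and (S2), the limit generator $\bar Y$ satisfies $\bar Y\psi\equiv0$. Under (S3b), the same two facts give $(\bar Y^2-\bar Y')\psi\equiv0$. In both cases Lemma \ref{lem:liouville} shows that $\psi$ is a polynomial.

\smallskip
\emph{Step 5. The map $V$ is a polynomial.}
All weights of $\fm$ are at least $\theta$, so \eqref{eq:words} applies whenever $u\bar q\ne0$. Thus $p(V)$ is a polynomial for every $p\in\fb^\perp$.

The space $\mathcal P$ contains the $k$th coordinate whenever $\tau^{m_k-w_k}\not\to0$. By \eqref{eq:separate}, $\fm^*=\fb^\perp+\mathcal P$. So $V$ is polynomial along every old generator.

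Now let $X=\lim X_j\ne0$ be a moving generator, where $X_j=\tau^{\nu}Y_*$ and $a=\deg Y_*$. In the limit $\nu=w_h(Y_*)\ge a$. Fix $Y\in\fa$ and put $y'=y*AY$. Brouwer's theorem, applied to $v\mapsto-U_j(Y,X_j+Kv)$ on a large multiple of $M$, gives
$$
 X_j'\in X_j+O(K)M\quad\text{with}\quad\alpha(y',AX_j')=X_j.
$$

Put $\rho=C\tau^{\nu/a}$, with $C$ so large that $X_j\in\frac14B_{\deg}(\rho)$. Let $A_l$ be the frame from (c) at $y'$ and scale $2^l\rho$. We claim that $AX_j'\in A_lB_{\deg}(2^l\rho)$ for all $l\ge0$. This holds for large $l$ by the norm bound in (c). If it holds for some $l\ge1$, then \eqref{eq:F2} gives $A_l^{-1}AX_j'\in\frac12B_{\deg}(2^{l-1}\rho)$, and \eqref{eq:unique} gives the claim for $l-1$. Applying \eqref{eq:F2} to $A_0$ now yields
\begin{equation}\label{eq:carnotline}
 U_j(Y,tX_j')-tU_j(Y,X_j')\in(2/D)B_{\deg|_\n}(\rho)\qquad(0\le t\le1).
\end{equation}

Use the coordinates on $\fm$ induced by the second basis $(Z_k')$, and write $a_k=\deg Z_k'$ and $m_k'=m_h(Z_k')$. Let $\mathcal Q$ be spanned by the coordinates with
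$$
 a_k\le a\qquad\text{and}\qquad\tau^{m_k'-\ell-\theta a_k}\not\to0.
$$
For these indices, (S2) gives $\rho^{a_k}\le C\tau^{\ell+\theta a_k}\le C'\tau^{m_k'}$. So \eqref{eq:carnotline} proves \eqref{eq:linear} for $\mathcal Q$. Moreover $X\mathcal Q=0$, since $[Y_*,\n]\subseteq\h^{a+1}$. Hence $p(V)$ is polynomial along $X$ for $p\in\mathcal Q$.

Suppose that $v\in\fb$ is homogeneous of weight less than $\nu+\theta$ and is killed by $\mathcal Q$. Then $\tau^{m_k'-\ell-\theta a_k}\to0$ for every $k$ in its support. For $a_k\le a$ this is the definition of $\mathcal Q$, and for $a_k>a$ it follows from $m_k'<\nu+\theta\le\ell+\theta a_k$. So $v_j\in o(1)\Xi$, and $v=0$ by \eqref{eq:separate}.

Thus $\fb^\perp+\mathcal Q$ contains every functional supported in weights less than $\nu+\theta$. The corresponding components of $V$ are polynomial along $X$. By \eqref{eq:pde} and induction on the weight, so are all the others. Lemma \ref{lem:liouville} shows that $V$ is a polynomial.

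\smallskip
\emph{Step 6. The new frame.}
Now $U$ is a polynomial, and by \eqref{eq:growth} it is independent of its first argument. Splitting the increment along $2AY'$ into two halves gives $U(2Y')=2U(Y')$. Hence $U(Y,Y')=\gamma_\infty Y'$ for a linear map $\gamma_\infty$.

Let $\gamma'=\lim\gamma_j(0,r)$. By \eqref{eq:holder}, $|(\gamma_\infty-\gamma')_{ki}|\le Cr^{m_k-w_i}$. Let $\gamma''$ consist of the entries of $\gamma_\infty-\gamma'$ with $m_k-w_i\le\kappa$. The remaining entries are $O(r^\kappa)$. For large $j$, the map $\gamma=-K\gamma''$, written in the basis $(Z_i)$, satisfies \eqref{eq:correction}. Put $A''=A'(1+\gamma)$. Then $A^{-1}A''=1-K(\gamma'+\gamma''+o(1))$, and so
$$
 \alpha(y*A''Y,A''Y')-Y'\in(Cr^\kappa+o(1))KM
$$
for $Y,Y'$ in a fixed multiple of $\Lambda$. By \eqref{eq:cocycle}, the polynomial $Y*_{A''}Y'-Y*Y'$ obeys a bound of the same form on $\Lambda\times\Lambda$. So does its bilinear part, which gives \eqref{eq:F1}. The constants are independent of $r$. If $r$ was chosen with $Cr^\kappa<\eta$, then $A''$ is an $\eta K$-frame for large $j$. This is a contradiction.
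\end{proof}

\begin{proposition}[Propagation]\label{prop:propagate}
If the first state of a segment is admissible, then so is the last.
\end{proposition}

\begin{proof}
We may assume that the segment is subdivided as above. Fix $0<\beta\le\theta/4$.

We first bound products of corrections. Let $\gamma_1,\dots,\gamma_N$ satisfy \eqref{eq:correction} at parameters $(h^{(l)},\tau_l)$, where $h^{(l)}$ increases, $\tau_1\ge2$, $\tau_{l+1}\ge2\tau_l$ and $\tau_N=\tau$. Put
$$
 b_k(h)=\sum_{i<k}\min(w_{i+1}-w_i,2\kappa).
$$
Then $b_k-b_i\ge\min(w_k-w_i,2\kappa)$ for all $i,k$. Since $m_k\le w_k$, the map $\gamma_l$ has norm $O(DK)$ with respect to the box with sides $\tau_l^{b_k(h^{(l)})}$. Each summand of $b_k$ is monotone in $h$ and at most $2\kappa$. So the sequence $b_k(h^{(l)})\log\tau_l$ has total variation $O(\kappa\log\tau)$. As $N\le\log_2\tau$, it follows for small $DK$ that
\begin{equation}\label{eq:product}
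 \bigl\|\bigl((1+\gamma_1)\cdots(1+\gamma_N)\bigr)^{\pm1}\bigr\|\le C\tau^{C\kappa+CDK},
\end{equation}
where $C$ depends only on the segment. Choose $\kappa$ with $C\kappa<\beta/8$.

By Lemma \ref{lem:compare}, changing $h$ by at most $2/\log\tau$ turns a family of $K$-frames into a family of $C_0K$-frames, where $C_0$ depends only on the segment. Take $r,D$ from Lemma \ref{lem:improve} with $\eta=1/C_0$. Choose $K$ very small in terms of $\beta$ and $D$. Then choose $\eps$ so small that (b) and (c) hold with constant $K/(C_0D)$, and that the frames of type $(h_0,\tau)$ have norm at most $\tau^{\beta/2}$. This is possible by hypothesis and Lemma \ref{lem:initial}, on any prescribed polynomial range of basepoints.

We construct a $K$-frame of type $(h,\tau)$ at $y$ recursively. If $(h-h_0)\log\tau\le1$, use the frame of type $(h_0,\tau)$. Otherwise put $h'=h-1/\log\tau$. Suppose that $K$-frames of type $(h',\tau')$ have been constructed for $\tau'\in[\tau/D,D\tau]$, at all points within distance $2\tau^{C_1}$ of $y$. Regard them as $C_0K$-frames of type $(h,\tau')$, and apply Lemma \ref{lem:improve}.

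Every frame so obtained at scale $\tau$ is a frame of type $(h_0,\tau')$ with $\tau'\le\tau$, multiplied by a product as in \eqref{eq:product}, with $C_0K$ in place of $K$. For large $\tau$ its norm is at most $\tau^\beta$. This supplies the norm bound in (a) at every step.

In each backward step, $h$ decreases by $1/\log\tau$, and $\log\log\tau$ changes by at most $2\log D/\log\tau$. Hence all scales used lie in $[\tau^{1/C_2},\tau^{C_2}]$, where $C_2$ depends only on $D$ and the segment. The recursion has depth $O(\log\tau)$, and it uses basepoints within a fixed power of $\tau$ from $y$. If we start at $h=h_1-C_2D/\log\tau$, the condition $(h_1-h)\log\tau\ge D$ holds throughout.

A last use of Lemma \ref{lem:compare} passes from this $h$ to $h_1$. It multiplies $K$ by a constant independent of $K$. Since $K$ can be arbitrarily small, the last state is admissible.
\end{proof}

\section{Reduction to an ideal of class two}\label{sec:ideals}

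We first join the initial state to states with prescribed large weights.

\begin{proposition}[Stretching]\label{prop:stretch}
Let $0\ne q\in\n^*$, and let $(Y_i,Y_i')$ be finitely many pairs in $\h$ with $Y_i^2q=Y_i'q$. There are $\vartheta\in(0,\frac12)$ and an admissible state $(w,m_w)$ such that
$$
 m_w>\vartheta,\qquad 2w(Y_i)\ge\mu-\vartheta,\qquad w(Y_i')\ge\mu-\vartheta.
$$
\end{proposition}

\begin{proof}
Let $\theta$ be small and put $\vartheta=(s+1)\theta$. We describe a finite sequence of segments starting from $w=\deg$. The process is \emph{interrupted} if $\min m_w$ reaches $\vartheta$.

In the first phase $\ell(h)=h$ runs from $0$ to $\mu-\vartheta$, and we maintain
\begin{equation}\label{eq:invariant}
 w\ge\min(\ell+\theta\deg,\widehat w)\quad\text{on }\n.
\end{equation}
This holds at the start. Given the weight at time $h_0$, put
$$
 E^a=\{v\in\n\cap\h^a:\widehat w_{h_0}(v)>h_0+\theta a\}\qquad(1\le a\le s).
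$$
Let a basis of each $E^a$ move with $\nu=h+\theta a$. End the segment at the first time when some nonzero $v\in E^a$ has $\widehat w_h(v)=h+\theta a$.

Condition \eqref{eq:invariant} persists. Indeed, let $\deg v=a$. If $v\in E^a$, then $w_h(v)\ge h+\theta a$. Otherwise $w_h(v)\ge w_{h_0}(v)\ge\widehat w_{h_0}(v)\ge\widehat w_h(v)$. Thus (S1), (S2) and (S3a) hold. For the next segment, no $E^a$ grows and at least one shrinks. So the phase has at most $ns+1$ segments.

In the second phase keep $\ell=\mu-\vartheta$. Move $Y_i$ and $Y_i'$ with weights $h/2$ and $h$, for $0\le h\le\ell$. Condition \eqref{eq:invariant} persists because $w$ increases and $\widehat w$ decreases. So this is a segment of type (S3b).

The final state is admissible by Lemma \ref{lem:initial} and Proposition \ref{prop:propagate}, whether or not the process is interrupted. It remains to avoid interruption. Fix a basis of each subspace of $\h$ once and for all. Each $E^a$ is cut out of $\n\cap\h^a$ by some of the finitely many functionals $uq$, where $u$ is a word in the initial basis and the earlier moving vectors. By induction on the number of segments, the moving vectors belong to a finite set independent of $\theta$.

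It follows that the subspace $\{m_w>\vartheta\}$ at an interruption belongs to a finite family of proper subspaces of $\n$, independent of $\theta$. By Lemma \ref{lem:floor}, there is no interruption when $\theta$ is small enough.
\end{proof}

Call a subspace $\ft\supseteq\n$ \emph{sufficient} if $[\h,\ft]\subseteq\n$ and the property of $\eps$-affine maps stated in Theorem \ref{thm:A} holds for $(\n,\ft)$. A map with $\pr f=\phi+\xi$ as in that theorem is said to be in \emph{normal form}.

\begin{lemma}[Normal form]\label{lem:normal}
The preimage of the center of $\h/\n$ is sufficient. For any sufficient $\ft$, the normal form may be taken tame.
\end{lemma}

\begin{proof}
After a right translation, assume $f(0)=0$. Put $b(x)=(-\pr f(x))*\phi_0(x)$. Apply \eqref{eq:absorb} at $0$ and at $x$. For small $\vartheta$, it shows that the polynomial map $g\mapsto(-\phi_xg)*b(x)*\phi_0g$ has sublinear growth. So this map is constant, and $\phi_x=\Ad(b(x))\phi_0$.

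The maps $\phi_x$ are bounded and $\phi_0$ is surjective. Hence $\Ad(b(x))$ and its logarithm are bounded. We may thus write $b(x)=b'(x)-\xi(x)$, with $b'$ bounded and $\xi$ central. The map $f*\sigma b'$ projects to $\phi_0+\xi$. It satisfies \eqref{eq:absorb} with $\phi_0$ in place of every $\phi_x$. This gives \eqref{eq:xi} with exponent $s\vartheta$.

Given a normal form, let $f_1$ be a tame map at bounded distance from it, and let $\xi_1$ be a mollification of $\xi$. The map $b_1=(-\pr f_1)*(\phi+\xi_1)$ is bounded, and hence so are its derivatives. Then $f_1*\sigma b_1$ is a tame normal form.
\end{proof}

\emph{From now on $\ft$ is a sufficient subspace of least dimension.} For a map in normal form we have $\phi_x=\phi$, and
\begin{equation}\label{eq:normalmodel}
 F_x(g)=\alpha_f(x,g)*\sigma\bigl(\xi(x)-\xi(x*g)\bigr).
\end{equation}

\begin{lemma}[Radicals are ideals]\label{lem:radical}
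For every $q\in\ft^*$, the subspace $\mathfrak r=\{U\in\ft:q([U,\ft])=0\}$ is an ideal of $\ft$.
\end{lemma}

\begin{proof}
Suppose that $U\in\mathfrak r$, $X\in\ft$ and $Z=[X,U]\notin\mathfrak r$. Then $q|_\n\ne0$. Apply Proposition \ref{prop:stretch} to $q|_\n$ and the pair $(0,U)$, and let $(w,m)$ be the resulting state. Put
$$
 a=\mu+\tfrac12,\qquad W=\{w\ge a\},\qquad\fk=\{m\ge a\}.
$$
Both $W$ and $\fk$ are ideals. We have $Z\in W$, $[W,\n]\subseteq\fk\subseteq W$ and $q(\fk)=0$. So $\lambda=q([\,\cdot\,,Z])$ is a nonzero functional on $\ft/\n$. We shall show that $\lambda\circ\xi$ is bounded when $\eps$ is small. A bounded perturbation then makes $\xi$ take values in $\ker\lambda$, contrary to the choice of $\ft$.

Choose $b>0$ such that $m$ has no value in $(a-b,a)$. Then $\tau^{-a}M$ lies within distance $\tau^{-b}$ of $\fk$. For a linear isomorphism $A:\h\to\g$, define a norm on $W/\fk$ by
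$$
 |Y|_A=\min_{v\in\fk}|A(Y+v)|.
$$
Let $\beta<b/2$. Suppose that $A,A'$ and their inverses have norm $O(\tau^\beta)$, and that $(A'^{-1}A-1)\Lambda\subseteq CM$. For $Y\in W$ we get $A'^{-1}AY\in Y+\fk+O(\tau^{-b}|Y|)$. Applied to a minimizing representative, this gives
\begin{equation}\label{eq:norms}
 |Y|_{A'}\le(1+C\tau^{2\beta-b})|Y|_A.
\end{equation}

Let $A_{x,\tau}$ be a frame for $F_x$ at $0$, with small constant $K$ and norm at most $\tau^\beta$, where also $\beta<1/2$. Apply \eqref{eq:norms} in both directions to consecutive dyadic scales. The associated norms converge to a norm $|\cdot|_x$ on $W/\fk$. Since $\tau_0$ is independent of $x$, the norms $|\cdot|_x$ are uniformly equivalent.

Fix $x$, and put $c=\sigma(\xi(0)-\xi(x))$ and $J=\Ad c$. By \eqref{eq:normalmodel},
$$
 F_x(g)=\bigl(J\alpha_{F_0}(x,g)\bigr)*v(g),\qquad v(g)\in\n,\quad|v(g)|\le C_x(1+d(g))^{s\vartheta},
$$
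where $\vartheta$ is the exponent in \eqref{eq:xi}. If $\vartheta$ is small in terms of the state, then $v(g)\in KM$ for $g\in A_{0,\tau}\Lambda$ and large $\tau$. Also $(J-1)\Lambda\subseteq o(1)\Lambda$ and $(J-1)M\subseteq o(1)M$ as $\tau\to\infty$.

By Lemma \ref{lem:compare}(i), $A_{0,\tau}J^{-1}$ therefore satisfies \eqref{eq:F2} for $F_x$ on $\frac12\Lambda$, with constant $O(K)$. Now \eqref{eq:unique} and \eqref{eq:norms} give $|JY|_x\le|Y|_0$ in the limit. So $\Ad c$ is bounded on $W/\fk$, uniformly in $x$. It is unipotent, so $\ad c$ is bounded there too. Hence $q([c,Z])$ is bounded, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Only the identity $[\ft,[\ft,\n]]=0$ remains. Suppose that $q\in\ft^*$ does not vanish on this space. Let $(Y_i)$ be a basis of $\ft$. By Lemma \ref{lem:radical}, each $Y_i^2q$ vanishes on $\mathfrak r$. The map $Y\mapsto Yq$ sends $\ft$ onto the annihilator of $\mathfrak r$ in $\ft^*$. So $Y_i^2q=Y_i'q$ for some $Y_i'\in\ft$.

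Apply Proposition \ref{prop:stretch} to $q|_\n$ and these pairs. There are $i,l$ and $v\in\n$ with $(Y_iY_lq)(v)\ne0$. Then
$$
 \vartheta<m_w(v)\le\mu-w(Y_i)-w(Y_l)\le\vartheta,
$$
which is impossible.
\end{proof}

\section{Averaging the Maurer--Cartan equation}\label{sec:average}

Let $f$ be tame and in normal form, with $\vartheta$ small in terms of $n$. Constants may now depend on $f$, but exponents depend only on $n$. On a ball of radius $O(R)$ about $0$, the form $\omega_{F_x}$ and each of its derivatives is $O(T)$, uniformly in $x$, where $T=R^{C\vartheta}$.

\subsection{The obstruction map}
Put $\z=[\ft,\n]$, and identify $E=\n/\z$ with a complement of $\z$ in $\n$. The ideal $\ft$ acts trivially on $E$ and on $\z$, so both are $\g$-modules through $\phi$. Write $C^k,Z^k,B^k$ for Lie algebra cochains, cocycles and coboundaries of $\g$. We regard forms on $G$ as functions with values in cochains, and write $d$ for the differential with module coefficients. The curvature of an $\h$-valued one-form is
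$$
 \mathcal F(\omega)(X,X')=X\omega(X')-X'\omega(X)-\omega([X,X'])+[\omega(X),\omega(X')].
$$
It vanishes for $\omega=\omega_{F_x}$.

Let $\Phi:\g\to\h$ be a linear lift of $\phi$. If $\eta$ and $\zeta$ have values in $E$ and $\z$, then the two components of $\mathcal F(\Phi+\eta+\zeta)$ are
\begin{equation}\label{eq:curv}
 \mathcal F(\Phi)_E+d\eta\qquad\text{and}\qquad d\zeta+Q(\eta),
\end{equation}
where $Q:C^1(E)\to C^2(\z)$ is a polynomial of degree at most two. Average the first component for $\omega_{F_0}$ against $\chi_R$. This shows that $\mathcal F(\Phi)_E$ is within $O(T/R)$ of $B^2(E)$, and hence belongs to it. We may therefore choose $\Phi$ with $\mathcal F(\Phi)_E=0$.

Let $\ob:C^1(E)\to C^2(\z)/B^2(\z)$ be induced by $Q$. By \eqref{eq:curv}, a cocycle $z\in Z^1(E)$ with $\ob(z)=0$ gives a homomorphism $\Phi+z+\zeta$ for some $\zeta\in C^1(\z)$. Write $\omega_{F_x}=\Phi+\eta^x+\zeta^x$. Then
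\begin{equation}\label{eq:flux}
 d\eta^x=0,\qquad\int\ob(\eta^x)\chi_R=O(T/R).
\end{equation}

Let $u:G\to E$ be smooth. The gauge transform of $\Phi+\eta$ by $u$ is $\Phi+(\eta+du)+\zeta'$, where $\zeta'$ has degree at most two in $u$, its first derivatives and $\eta$. Covariance of the curvature gives $d\zeta'+Q(\eta+du)=Q(\eta)-[u,d\eta]$. With norms taken on the support of $\chi_R$, we obtain
\begin{equation}\label{eq:gauge}
 \Bigl|\int\bigl(\ob(\eta+du)-\ob(\eta)\bigr)\chi_R\Bigr|
 \le\frac CR\bigl(1+\|u\|_{C^1}+\|\eta\|_\infty\bigr)^2+C\|u\|_\infty\|d\eta\|_\infty.
\end{equation}

Modulo $\z$, the group $\exp\ft$ acts on $\Phi+C^1(E)$ by translations. These translations form a subspace
$$
 \mathcal D=\{e^{\ad u}\Phi-\Phi\bmod\z:u\in\ft\}\subseteq Z^1(E).
$$
Since $\ft$ centralizes $\z$, the restriction of $\ob$ to $Z^1(E)$ is $\mathcal D$-invariant. After composing with a linear projection onto $Z^1(E)$, it defines a polynomial $\overline\ob$ on $C^1(E)/\mathcal D$.

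\begin{lemma}[A bounded representative]\label{lem:bounded}
There is a bounded continuous map $\Theta:G\to C^1(E)/\mathcal D$ such that, on any ball of radius $O(R)$ about $0$ and uniformly in $x$,
$$
 \eta^x(g)\equiv\Theta(x*g)+\nabla\upsilon(g)+O(T^2/R)\pmod{\mathcal D}.
$$
Here $\nabla$ is the ordinary derivative, and $\upsilon=\upsilon_{x,R}$ is $E$-valued and $O(T^3)$. The affine map $k\mapsto\pi(\Phi+k)$ sends $\mathcal K(\Theta)$ onto $\mathcal A(f)$.
\end{lemma}

\begin{proof}
Regard $\xi$ as $\ft$-valued by means of $\sigma$. Then $\omega_f=\Phi+\nabla\xi+\eta^\flat$, where $\eta^\flat$ is bounded and $\n$-valued. Put $u=\xi-\xi(x)$. Differentiating \eqref{eq:normalmodel} gives, modulo $\z$,
$$
 \omega_{F_x}=e^{\ad u}\Phi+\eta^\flat+\tfrac12[u,\nabla u],
$$
with the right side evaluated at $x*g$.

Put $\xi_0=\xi$. For $k\ge1$ put $\xi_k(y)=\int\xi(y*g)\chi_{2^k}(g)\,dg$. Write $\delta_k=\xi_k-\xi_{k+1}$ and $u_k=\xi_k-\xi(x)$. By \eqref{eq:xi}, $|\delta_k|\le C2^{k\vartheta}$ and $|\nabla\xi_k|\le C2^{k(\vartheta-1)}$. We have the identity
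$$
 [u_k,\nabla u_k]-[u_{k+1},\nabla u_{k+1}]=[\delta_k,\nabla\xi_k+\nabla\xi_{k+1}]+\nabla[u_{k+1},\delta_k].
$$
Sum it over $2^k\le R$. The first assertion follows with
$$
 \Theta=\eta^\flat+\tfrac12\sum_{k\ge0}[\delta_k,\nabla\xi_k+\nabla\xi_{k+1}],
$$
a uniformly convergent series. For the second, $\pi$ kills all brackets. Also $\nabla\xi=\nabla\xi_k+\nabla(\xi-\xi_k)$ for every $k$, so $\nabla\xi$ averages to zero along every F\o lner sequence.
\end{proof}

\subsection{Smoothing along a central series}
Choose a basis $X_1,\dots,X_n$ of $\g$ such that the spaces $\g_i=\operatorname{span}\{X_1,\dots,X_i\}$ satisfy $[\g,\g_i]\subseteq\g_{i-1}$. Let $\nu_i$ be the algebraic action of $X_i$ on $C^*(E)$, and choose $N=N(n)$ with $\nu_i^N=0$. Fix $\varphi\in C_c^\infty(\RR)$ with integral one and vanishing moments of orders $1,\dots,N-1$. For a small $\delta=\delta(n)>0$, put $r_i=R^{\delta^i}$ and
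$$
 P_i\eta(y)=\int\eta(y*(r_itX_i))\varphi(t)\,dt,\qquad P=P_n\cdots P_1.
$$

\begin{lemma}[Smoothing preserves the obstruction]\label{lem:smooth}
On the support of $\chi_R$, the values of $P\eta^x$ lie within $O(T/r_n)$ of $Z^1(E)$, and
$$
 \int\ob(P\eta^x)\chi_R=O(T^2/r_n).
$$
\end{lemma}

\begin{proof}
Put $\eta_0=\eta^x$ and $\eta_i=P_i\eta_{i-1}$. We claim that
\begin{equation}\label{eq:induction}
 \|\eta_i\|_{C^{N+2}}=O(T),\qquad
 \|d\eta_i\|_{C^{N+1}}+\sum_{l\le i}\|X_l\eta_i\|_{C^{N+1}}=O(T/r_i),
\end{equation}
on balls of radius comparable to $R$ that shrink slightly with $i$. This holds for $i=0$. Commuting a derivative past translation by $tX_i$ produces only derivatives in directions from the ideal $\g_{i-1}$, with coefficients polynomial in $t$. On $\eta_{i-1}$ these terms are $O(Tr_i^C/r_{i-1})$, which is $O(T/r_i)$ when $\delta$ is small. The derivative $X_iP_i$ gains a factor $1/r_i$ by integration by parts. This proves \eqref{eq:induction}. For $i=n$ it gives the first assertion.

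Let $\partial$ denote differentiation of coefficients along $X_i$, and let $\iota$ denote contraction with $X_i$. Taylor's formula gives $1-P_i=I_i\partial^N$, where $I_i$ is convolution along $X_i$ with a kernel of mass $O(r_i^N)$ and support of length $O(r_i)$. Cartan's formula reads $d\iota+\iota d=\partial+\nu_i$. As $\partial$ and $\nu_i$ commute,
$$
 \partial^N=S_i(d\iota+\iota d),\qquad S_i=\sum_{k<N}(-\nu_i)^k\partial^{N-1-k}.
$$
The operator $[d,\nu_i]=-[d,\partial]$ involves only derivatives in directions from $\g_{i-1}$. Put $u_i=I_iS_i\iota\eta_{i-1}$. By \eqref{eq:induction},
$$
 \eta_i=\eta_{i-1}-du_i+O(Tr_i^C/r_{i-1}),\qquad\|u_i\|_{C^1}=O(Tr_i^C).
$$
Now \eqref{eq:gauge} shows that $\int\ob(\eta_i)\chi_R$ and $\int\ob(\eta_{i-1})\chi_R$ differ by $O(T^2r_i^{2C}/r_{i-1})=O(T^2/r_i)$. Sum over $i$ and use \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
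Choose $\vartheta$ so small that $T^3/r_n\to0$ as $R\to\infty$. Take $\eps$ from Theorem \ref{thm:A}, and put $f$ in tame normal form. Let $L$ be an extreme point of $\mathcal A(f)$. By Lemma \ref{lem:bounded}, there is an extreme point $k$ of $\mathcal K(\Theta)$ with $\pi(\Phi+k)=L$. Let $x=x_j$ and $R=R_j$ be as in Lemma \ref{lem:extreme}.

Write $\varphi$ as an affine combination of two smooth compactly supported probability densities. Then $P$ is a fixed affine combination of averaging operators with probability densities $p$, supported in $\{d\le o(R)\}$. In the coordinates $(t_nX_n)*\dots*(t_1X_1)$, each $p$ is a product density. The coefficient of $\partial/\partial t_i$ in a left-invariant field is a polynomial in $t_{i+1},\dots,t_n$. Hence $\|Xp\|_{L^1}=O(1/r_n)$.

So these densities form F\o lner sequences, and $P\nabla\upsilon=O(T^3/r_n)$. By Lemmas \ref{lem:extreme} and \ref{lem:bounded}, the class of $P\eta^x$ modulo $\mathcal D$ is uniformly bounded on the support of $\chi_R$, and its $L^1(\chi_R)$-distance from $k$ tends to zero.

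By Lemma \ref{lem:smooth}, $k$ is the class of some $z\in Z^1(E)$, and $\ob(P\eta^x)=\overline\ob(P\eta^x)+O(T^2/r_n)$. Integrating against $\chi_R$ and passing to the limit gives $\ob(z)=0$. We obtain a homomorphism $\Phi+z+\zeta:\g\to\h$ that induces $L$. By Lemma \ref{lem:A}, $L$ is invertible. The homomorphism is therefore surjective, and it is bijective because $\dim\g=\dim\h$.
\end{proof}

\begin{corollary}[Small linearization sets]\label{cor:small}
For every $H$ and every norm on $V_H$ there is $\eps'>0$ with the following property. If a quasi-isometry $f:G\to H$ has an extreme point $L\in\mathcal A(f)$ with $\|L'L^{-1}-1\|\le\eps'$ for all $L'\in\mathcal A(f)$, then $L$ is induced by an isomorphism $G\to H$. In particular, $G\cong H$ if and only if $\mathcal A(f)$ is a single point for some quasi-isometry $f:G\to H$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:A}, $L$ extends to a graded isomorphism $\widehat L$. For each pointed blow-down $F$, the first-layer differential of $F\widehat L^{-1}$ is within $\eps'$ of the identity almost everywhere. Integrate along almost every horizontal line and use continuity. The increments of $F\widehat L^{-1}$ along horizontal segments of bounded length then differ from those of the identity by $O(\eps')$. Every point of the unit ball is reached by boundedly many such segments. So $f$ is $O(\eps')$-affine, and Theorem \ref{thm:B} applies. Conversely, $\mathcal A(f)$ is a single point when $f$ is an isomorphism.
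\end{proof}

This applies to the quasi-isometries of bounded Abelian defect studied in \cite[Section 5]{MST}, whose linearization sets are single points.

\section{Optimal multiplicative constants}\label{sec:constants}

\begin{lemma}[Small distortion implies almost affine]\label{lem:distortion}
Fix a norm on $V_H$ and $\eps>0$. There is $\delta>0$ with the following property. Suppose that, for some norm on $V_G$, all pointed blow-downs of a quasi-isometry $f:G\to H$ are $(1+\delta)$-bi-Lipschitz for the associated Carnot--Carath\'eodory metrics. Then $f$ is $\eps$-affine.
\end{lemma}

\begin{proof}
Let $F$ be a pointed blow-down and $\widehat L$ one of its Pansu differentials. Then $F\widehat L^{-1}$ is a $(1+\delta)^2$-bi-Lipschitz homeomorphism of $H_\infty$ fixing the origin. By the Arzel\`a--Ascoli theorem, on any fixed ball it is uniformly close to an isometry $I$ fixing the origin, provided that $\delta$ is small. Such an isometry is a graded automorphism \cite{LO}. Take $A=(I\widehat L)^{-1}$.
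\end{proof}

Together with Theorem \ref{thm:B}, this also covers left-invariant Riemannian metrics. For each such metric on $H$ there is $\delta>0$ such that a $(1+\delta,C)$-quasi-isometry $G\to H$ forces $G\cong H$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \cite{Pa83}, the word metrics are asymptotic to the Carnot--Carath\'eodory metrics defined by the chosen norms on $V_G$ and $V_H$. Take $\eps$ from Theorem \ref{thm:B} and $\delta$ from Lemma \ref{lem:distortion}.

A $(\lambda,C)$-quasi-isometry $\Gamma\to\Gamma'$ extends to a quasi-isometry $f:G\to H$ whose pointed blow-downs are $\lambda$-bi-Lipschitz. If $\lambda<1+\delta$, every extreme point $L$ of $\mathcal A(f)$ is induced by an isomorphism. By Lemma \ref{lem:A}, $\|L^{\pm1}\|\le\lambda$. Hence $\lambda_{\rm Lie}\le\lambda_{\rm QI}$ whenever $\lambda_{\rm QI}<1+\delta$.

Conversely, let an isomorphism $G\to H$ induce $L$, with $\|L^{\pm1}\|\le\lambda$. Its associated graded map is $\lambda$-bi-Lipschitz. Restrict the isomorphism to $\Gamma$ and move its values a bounded distance into $\Gamma'$. By Pansu's asymptotics, the resulting map is a $(\lambda',C_{\lambda'})$-quasi-isometry for every $\lambda'>\lambda$. So $\lambda_{\rm QI}\le\lambda_{\rm Lie}$ always.

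The image of the real algebraic group $\operatorname{Aut}(\h)$ in $\operatorname{GL}(V_H)$ is closed. The infimum defining $\lambda_{\rm Lie}$ is therefore attained when it is finite. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The unit ball in $V_G$ for $S^2$ is twice the unit ball for $S$. So a dilation of $G_\infty$ is an isometry between the two cones. If $G$ is Carnot, this dilation is induced by an automorphism of $G$, and $\lambda_{\rm QI}=1$.

Conversely, suppose that $\lambda_{\rm QI}=1$. By Theorem \ref{thm:C}, some automorphism of $\g$ induces a map $L$ such that $L/2$ preserves the unit ball for $S$. This ball is a polytope, so $L/2$ has finite order $k$. The $k$th power of the automorphism acts on $\g^a/\g^{a+1}$ as the scalar $2^{ka}$. Its generalized eigenspaces form a Carnot grading of $\g$.
\end{proof}

\end{document}
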